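# No polylogarithmic dimension reduction in $\ell_p$ for any $p\neq2$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Fix $1<p<\infty$ with $p\ne2$. We construct $n$-point subsets of $\ell_p$ whose constant-distortion embeddings into $\ell_p^k$ all have $k\ge\exp\exp(c\sqrt{\log\log n})$. This exceeds every power of $\log n$. For $1<p<2$ it was open whether $k=O(\log n)$ suffices. It follows that, among $f$-divergences of order $p$, only those of Hellinger type ($p=2$) admit polylogarithmic dimension reduction. We also prove a nearly exponential lower bound for the uniform approximation function of $L_p$.

## 1. Introduction

Let $k_p(n,D)$ be the least $k$ such that every $n$-point subset of $\ell_p$ embeds into $\ell_p^k$ with distortion at most $D$. The embedding may be nonlinear and may depend on the set. Johnson and Lindenstrauss proved that $k_2(n,D)=O_D(\log n)$ for $D>1$, and asked what happens in other spaces [JL, Problem 3].

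Abdullah, Kumar, McGregor, Vassilvitskii and Venkatasubramanian [AKMVV] proved an analogue on the probability simplex for the Hellinger, Jensen–Shannon and symmetric $\chi^2$ divergences. Their proof relies on the Hilbertian structure of these distances. Whether such structure is necessary leads directly to the problem for $\ell_p$.

**Previous results.** For fixed $D>1$, the best known bounds were as follows.

- For $p=1$, Brinkman and Charikar [BC] proved $k_1(n,D)\ge n^{\Omega(1/D^2)}$.
- For $p>2$, Naor and Ren [NR] proved $k_p(n,D)\gtrsim(\log n/(\log\log n)^2)^{p/2}$ for arbitrarily large $n$.
- For $1<p<2$, only the volume bound $\Omega(\log n)$ was known. Naor and Ren conjectured that $O(\log n)$ dimensions do not suffice.
- For $1<p<\infty$ with $p\neq2$, OpenAI [O] proved $k_p(n,D)\le\exp(C_{p,D}(\log n)^{\gamma})$, where $\gamma=2-p$ for $p<2$ and $\gamma=1-2/p$ for $p>2$.

Thus polylogarithmic dimension reduction had not been excluded for any $1<p<\infty$.

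**New results.** Unless stated otherwise, $1<p<\infty$ and $p\neq2$. The letters $C,c$ denote positive constants that depend only on $p$ and may change from line to line.

**Theorem 1.** If $n\ge3$ and $(\log\log n)^{-1/2}\le\varepsilon\le c$, then
$$k_p\big(n,(\log n)^{\varepsilon}\big)\ \ge\ (\log n)^{\exp(c/\varepsilon)}.$$
In particular, for all large $n$ and all $D\le\exp(\sqrt{\log\log n})$,
$$k_p(n,D)\ \ge\ \exp\exp\big(c\sqrt{\log\log n}\big).$$

This proves the Naor–Ren conjecture. It also rules out dimension $\exp((\log\log n)^A)$ at constant distortion, for every $A$ and on both sides of $p=2$. A gap remains between Theorem 1 and the upper bound of [O].

For a convex function $f$, let $D_f(\mu,\nu)=\sum_i\mu_if(\nu_i/\mu_i)$. Say that $f$ has *order* $p\ge1$ if $f(t)\asymp|t-1|^p/(t+1)^{p-1}$ on $[0,\infty)$. Every order occurs, since the right side is itself convex. Total variation has order 1, and the three divergences of [AKMVV] have order 2.

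**Corollary 2.** Let $f$ have order $p\ge1$. The following holds if and only if $p=2$: any $n$ finitely supported distributions can be mapped to distributions on $(\log n)^{O(1)}$ outcomes, preserving all values of $D_f$ up to a common scale and a constant factor.

Section 6 also improves a theorem of Bourgain on the uniform approximation property of $L_p$.

**Method.** The hard set is a fine net in a union of low-dimensional subspaces of $L_p(\Omega)$, where $\Omega$ is a vector space over a finite field. The subspaces are indexed by a tree. Smoothing an embedding of the net gives a bounded linear map on each subspace, and these maps nearly agree along edges of the tree.

We follow a quantity called the *peak*. It measures how much of the norm is carried by target coordinates that each concentrate on one cell of a partition of $\Omega$. Because $p\ne2$, the peak is large at the root, and certain random refinements of the partition barely change it. After many refinements the cells are tiny, so a large peak requires very many coordinates.

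Several ingredients have precedents. Rigidity of $L_p$ multipliers was used by Bourgain [B], and incidence operators whose dimension depends on $p$ by Lafforgue and de la Salle [LS]. Lemma 5 adapts the consistency-graph argument of Raz and Safra [RS]. Section 3 applies a hybrid argument in the style of Naor and Reingold [NRe] to matrix product states. The smoothing in Section 4 is in the spirit of Bourgain's discretization theorem; see [GNS]. The proof of Theorem 1 uses only textbook results.

## 2. Hashing a matrix preserves peaks

Let $\mathbb F$ be the field with $q$ elements. Put
$$p'=\frac p{p-1},\qquad P=\max(p,p')>2,\qquad r=\Big\lceil\frac{3P}{P-2}\Big\rceil\ge4 .$$

Let $\Omega$ be a finite probability space, $V\subseteq L_p(\Omega)$ a subspace, $I$ a finite set, and $A:V\to\ell_p([k]\times I)$ a linear map. A *labelling* is a map $X$ from $\Omega$ to a finite set such that every indicator $1_{X=x}$ lies in $V$. Any function of a labelling is a labelling. The *peak* of $X$ is
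$$\psi_A(X)=\Big(\sum_{j=1}^k\ \max_{i\in I,\;x}\big|(A1_{X=x})_{j,i}\big|^p\Big)^{1/p}.$$
It depends only on the partition defined by $X$. We will often use the bound
$$\sum_x\|A1_{X=x}\|_p^p\le\|A\|^p.\tag{1}$$

**Proposition 3.** Let $r\le a,b\le2r$. Let $(X,Y)$ be a labelling in which $X$ takes values in $\mathbb F^{a\times b}$. If $G$ is a uniformly random $r\times a$ matrix of rank $r$, then
$$\Big|\big(\mathbb E\,\psi_A(GX,Y)^p\big)^{1/p}-\psi_A(X,Y)\Big|\le Cq^{-c}\|A\|.$$
By transposition, the same holds for reducing the number of columns to $r$.

For the proof, regard an $a\times b$ matrix $x$ as a linear map $\mathbb F^a\to\mathbb F^b$ acting on row vectors. For $z=(i,x)$ with $i\in I$, and a subspace $U\subseteq\mathbb F^a$, write $z|_U=(i,x|_U)$. Define
$$\xi_j(i,x)=(A1_{X=x})_{j,i},\qquad \xi_{j,U}(i,y)=(A1_{X|_U=y})_{j,i}.$$

From now on $U$ denotes a hyperplane of $\mathbb F^a$, and $W$ a subspace of codimension 2. All averages over them are uniform. There are $M=(q^a-1)/(q-1)\ge q^{a-1}$ hyperplanes. A random one contains a given nonzero vector with probability at most $1/q$.

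**Lemma 4 (averaging).** Let $a\ge r$ and $b\le a+1$. Put $e_j=\max_z|\mathbb E_U\,\xi_{j,U}(z|_U)-\xi_j(z)|$. Then
$$\|(e_j)_j\|_p\le\epsilon_a\|A\|,\qquad\text{where }\ \epsilon_a=q^{1-a(1-2/P)}\le 1/q .$$

*Proof.* A nonzero matrix vanishes on $U$ exactly when it has rank one and kernel $U$. Let $\kappa(y)=1/M$ if $y$ has rank one, and $\kappa(y)=0$ otherwise. Then
$$v_x:=\mathbb E_U1_{X|_U=x|_U}-1_{X=x}=\sum_y\kappa(y)1_{X=x+y},\tag{2}$$
and $e_j=\max_{i,x}|(Av_x)_{j,i}|$. There are $M(q^b-1)$ matrices of rank one, so
$$\|\kappa\|_P^P\le q^{\,b-(P-1)(a-1)}\le\epsilon_a^P.$$

If $p<2$, Hölder's inequality gives $e_j\le\|\kappa\|_{p'}\|\xi_j\|_p$, and we apply (1). If $p>2$, then $\sum_x\|v_x\|_p^p=\|\kappa\|_p^p$, and therefore $\sum_je_j^p\le\sum_x\|Av_x\|_p^p\le\epsilon_a^p\|A\|^p$. ∎

Lemma 4 shows that restriction to a random hyperplane does not destroy peaks. The next lemma will show that it does not create them.

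**Lemma 5 (decoding).** Let $a\ge4$. For each $W$, let $\xi_W$ be a real function on $I\times\operatorname{Hom}(W,\mathbb F^b)$. Put
$$m=\max_z|\mathbb E_W\,\xi_W(z|_W)|,\qquad m(U)=\max_z|\mathbb E_{W\subset U}\,\xi_W(z|_W)|.$$
Then
$$\big(\mathbb E_U\,m(U)^p\big)^{1/p}\le m+Cq^{-c}\big(\mathbb E_W\|\xi_W\|_p^p\big)^{1/p}.$$

*Proof.* Put $N(W)=\|\xi_W\|_p$. By homogeneity, assume $\mathbb EN^p=1$.

*Step 1: mixing.* Choose $W$ at random, and then two independent hyperplanes containing it. They coincide with probability $1/(q+1)$. Otherwise they form a uniformly random distinct pair. Hence every mean-zero function $\phi$ on hyperplanes satisfies
$$\mathbb E_W\big(\mathbb E_{U\supset W}\phi(U)\big)^2\le\frac{\mathbb E\phi^2}{q+1}.$$
Write $\mathcal Mg(U)=\mathbb E_{W\subset U}\,g(W)$. By duality, the operator $g\mapsto\mathcal Mg-\mathbb Eg$ has norm at most $q^{-1/2}$ on $L_2$. Its norm is at most 2 on $L_1$ and on $L_\infty$. The Riesz–Thorin theorem gives
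$$\|\mathcal Mg-\mathbb Eg\|_{L_p}\le2q^{-1/P}\|g\|_{L_p}.\tag{3}$$

Let $\eta=q^{-1/(8P^2)}$ and $\mathcal B=\{U:m(U)>m+\eta\}$, and let $\rho$ be the measure of $\mathcal B$. For each $U$, choose $z_U=(i_U,x_U)$ attaining $m(U)$. Say that $z$ *explains* $U$ if $U\in\mathcal B$ and $z|_U=z_U|_U$.

Fix $z$ and put $g(W)=\xi_W(z|_W)$, so that $\|g\|_{L_p}\le1$. If $z$ explains $U$, then $|\mathcal Mg(U)-\mathbb Eg|>\eta$. By (3) and Markov's inequality, the fraction of hyperplanes explained by any one $z$ is at most
$$\beta=(2q^{-1/P}/\eta)^p\le Cq^{-1/(2P)}.$$

*Step 2: few pairs are consistent.* Write $U\sim U'$ if both lie in $\mathcal B$ and $z_U|_{U\cap U'}=z_{U'}|_{U\cap U'}$. Let $\alpha=\Pr[U\sim U']$ for independent $U,U'$. By Cauchy–Schwarz,
$$\alpha^2\le\Pr[U\sim U_1\text{ and }U\sim U_2]$$
for independent $U,U_1,U_2$.

The event $U_1=U_2$ has probability at most $1/q$. Fix distinct $U_1,U_2\in\mathcal B$ and put $W=U_1\cap U_2$. If $i_{U_1}\ne i_{U_2}$, they have no common neighbour. Otherwise there are two cases.

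- Suppose that $x_{U_1}$ and $x_{U_2}$ differ on $W$. For a common neighbour $U$, they agree on $U\cap W$. So $U\cap W$ equals the kernel of $(x_{U_1}-x_{U_2})|_W$, and this kernel has dimension $a-3\ge1$. A random $U$ contains it with probability at most $1/q$.
- Suppose that they agree on $W$. Then a single $z$ explains both $U_1$ and $U_2$. A hyperplane $U\not\supset W$ is spanned by $U\cap U_1$ and $U\cap U_2$. If such a $U$ is a common neighbour, then $z$ explains it. So the common neighbours have measure at most $1/q+\beta$.

Therefore $\alpha^2\le2/q+\beta$, and $\alpha\le Cq^{-1/(4P)}$.

*Step 3: $\mathcal B$ is small.* Put $\pi_W(y)=\Pr_{U\supset W}[U\in\mathcal B,\ z_U|_W=y]$. The description of pairs in Step 1, together with $M\ge q+1$, gives
$$\mathbb E_W\sum_y\pi_W(y)^2\le\alpha+1/q.$$
By the definition of $\mathcal B$ and Hölder's inequality,
$$\rho\eta\le\mathbb E_W\sum_y|\xi_W(y)|\,\pi_W(y)\le\Big(\mathbb E_W\sum_y\pi_W(y)^{p'}\Big)^{1/p'}\le\Big(\mathbb E_W\sum_y\pi_W(y)^2\Big)^{1/P}.$$
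If $p'>2$, the last inequality holds because $\pi_W\le1$. If $p'<2$, it is Jensen's inequality for $t^{p'-1}$ with the subprobability weights $\pi_W$. The right side is at most $Cq^{-1/(4P^2)}=C\eta^2$. Hence $\rho\le C\eta$.

Finally, $m(U)\le m+\eta$ outside $\mathcal B$, and $m(U)\le\mathcal MN(U)$ everywhere. By (3),
$$\big(\mathbb E\,m(U)^p\big)^{1/p}\le m+\eta+\|1_{\mathcal B}\,\mathcal MN\|_{L_p}\le m+\eta+\rho^{1/p}+2q^{-1/P}.\qquad∎$$

*Proof of Proposition 3.* We first remove $Y$. For functions $v$ of $X$, define $A'v=(A(v1_{Y=y}))_y$, and absorb the index $y$ into $I$. Then $\|A'\|\le\|A\|$, and $\psi_{A'}(\phi(X))=\psi_A(\phi(X),Y)$ for every map $\phi$. So we may assume that $Y$ is constant.

We claim that, if $a>r$ and $b\le a$, then
$$\Big|\big(\mathbb E_U\,\psi_A(X|_U)^p\big)^{1/p}-\psi_A(X)\Big|\le Cq^{-c}\|A\|.\tag{4}$$
Apply Lemma 4 to $X$ and to each $X|_U$. This gives error vectors $(e_j)$ and $(e_j(U))$, each of $\ell_p$ norm at most $\|A\|/q$. Let $m_j$ and $m_j(U)$ be the quantities of Lemma 5 for the family $(\xi_{j,W})_W$. Then
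$$\begin{aligned}
\|\xi_j\|_\infty&\le\mathbb E_U\|\xi_{j,U}\|_\infty+e_j,\\
\|\xi_{j,U}\|_\infty&\le m_j(U)+e_j(U),\\
m_j&\le\|\xi_j\|_\infty+e_j+\mathbb E_U\,e_j(U).
\end{aligned}$$
Take $\ell_p$ norms in $j$ and $L_p$ norms in $U$. The first line gives one direction of (4). The other two lines and Lemma 5 give the other direction, since $\sum_j\mathbb E_W\|\xi_{j,W}\|_p^p\le\|A\|^p$ by (1).

In matrix terms, (4) allows us to multiply $X$ by a random full-rank $(a-1)\times a$ matrix. Apply (4) or its transpose at most $2r$ times, always reducing a largest dimension, until the matrix is $r\times r$. Products of independent uniform surjections are uniform surjections, and invertible factors do not change peaks. So $\psi_A(X)$ is within $Cq^{-c}\|A\|$ of
$$\big(\mathbb E\,\psi_A(GXH^{\mathsf T})^p\big)^{1/p},$$
where $H$ is an independent uniform $r\times b$ matrix of rank $r$. The same argument, applied to $GX$ for each fixed $G$, shows that $(\mathbb E\,\psi_A(GX)^p)^{1/p}$ is also within $Cq^{-c}\|A\|$ of this number. ∎

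## 3. A hash with the same peak as two copies of itself

Fix $h\ge1$. Let
$$\Omega=\mathbb F^r\otimes(\mathbb F^2)^{\otimes h}\otimes\mathbb F^r$$
with the uniform measure, and put $\Delta=q^{11r^2h}$.

**Proposition 6.** There are a subspace $V\subseteq L_p(\Omega)$ with $\dim V\le\Delta$, and a random linear surjection $X:\Omega\to\mathbb F^r\otimes\mathbb F^r$ with at most $q^{2r^2h}$ possible values, such that the following hold. Here $X'$ is an independent copy of $X$.

(a) The pair $(X,X')$ is always a labelling for $V$.

(b) For every nonzero $\omega\in\Omega$, $\Pr[X\omega=0]\le h/q$.

(c) For every $k$, every $I$ and every linear map $A:V\to\ell_p([k]\times I)$,
$$\Big|\big(\mathbb E\,\psi_A(X,X')^p\big)^{1/p}-\big(\mathbb E\,\psi_A(X)^p\big)^{1/p}\Big|\le Chq^{-c}\|A\|.$$

*Proof.* For $1\le i\le h$, choose independent uniform linear surjections
$$G_i,G_i':\mathbb F^r\otimes\mathbb F^2\to\mathbb F^r,\qquad H_i:\mathbb F^2\otimes\mathbb F^r\to\mathbb F^r.$$
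Starting from $\mathsf L_0=\mathsf R_h=\mathrm{id}_{\mathbb F^r}$, define
$$\mathsf L_i=G_i\circ(\mathsf L_{i-1}\otimes\mathrm{id}_{\mathbb F^2}),\qquad \mathsf R_{i-1}=H_i\circ(\mathrm{id}_{\mathbb F^2}\otimes\mathsf R_i).$$
Thus $\mathsf L_i$ maps $\mathbb F^r\otimes(\mathbb F^2)^{\otimes i}$ onto $\mathbb F^r$, and $\mathsf R_i$ maps $(\mathbb F^2)^{\otimes(h-i)}\otimes\mathbb F^r$ onto $\mathbb F^r$. Define maps on $\Omega$ by
$$X_i=\mathsf L_i\otimes\mathsf R_i\quad(0\le i\le h),\qquad Z_i=\mathsf L_{i-1}\otimes\mathrm{id}_{\mathbb F^2}\otimes\mathsf R_i\quad(1\le i\le h).$$
Then
$$X_{i-1}=(\mathrm{id}\otimes H_i)Z_i,\qquad X_i=(G_i\otimes\mathrm{id})Z_i.\tag{5}$$

Define $X_i'$ and $Z_i'$ in the same way, using the maps $G_i'$ and the *same* maps $H_i$. Then $X_0=X_0'$, while $X:=X_h$ and $X':=X_h'$ are independent and identically distributed. The map $X$ is determined by $G_1,\dots,G_h$, so it has at most $q^{2r^2h}$ values.

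Let $V$ be the span of the indicators of all fibres of $(Z_i,Z_i')$, over all $i$ and all choices of the surjections. Then $\dim V\le hq^{6r^2h+4r^2}\le\Delta$, and (a) follows from (5).

For (b), suppose that $(\mathsf L_{i-1}\otimes\mathrm{id})\omega\ne0$. View it as a matrix with columns in $\mathbb F^r\otimes\mathbb F^2$, and pick a nonzero column. The map $G_i$ kills this column with probability $(q^r-1)/(q^{2r}-1)\le1/q$. Summing over $i$ proves (b).

For (c), write $\Psi(Y)=(\mathbb E\,\psi_A(Y)^p)^{1/p}$, and write $\approx$ for equality up to $Cq^{-c}\|A\|$. The maps $G_i,G_i',H_i$ are independent of each other and of $(Z_i,Z_i')$. So (5) and Proposition 3, applied conditionally, give
$$\Psi(X_{i-1})\approx\Psi(Z_i)\approx\Psi(X_i)$$
and
$$\Psi(X_{i-1},X'_{i-1})\approx\Psi(Z_i,Z_i')\approx\Psi(X_i,Z_i')\approx\Psi(X_i,X_i').$$
In the steps that use $G_i$ or $G_i'$, we view $Z_i$ or $Z'_i$ as a $2r\times r$ matrix and reduce its rows. In the steps that use $H_i$, we view $Z_i$ as an $r\times2r$ matrix and reduce its columns. For the pair $(Z_i,Z_i')$, we first stack the two $r\times 2r$ matrices into one $2r\times2r$ matrix.

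Sum the errors over $i$, and use $\Psi(X_0,X_0')=\Psi(X_0)$. ∎

## 4. From an embedding to a tree of linear maps

Consider a finite rooted tree of depth $T$ with root $o$. To each vertex $w$ attach a nonzero subspace $F_w$, of dimension at most $d$, of a fixed finite-dimensional normed space. Assume that $F_w\subseteq F_{w'}$ whenever $w'$ is a child of $w$.

Fix $k,D\ge1$ and $0<\delta\le1/2$. Put
$$\tau=\frac{\delta}{12kDd},\qquad\sigma=\tau^{2T+4}.$$
Choose a $\sigma$-net of size at most $(3/\sigma)^d$ in the unit ball $B_w$ of each $F_w$. Let $\mathcal N$ be the union of these nets.

**Lemma 7.** Suppose that $\mathcal N$ embeds into $\ell_p^k$ with distortion at most $D$. Then there is a random family of linear maps $A_w:F_w\to\ell_p^k$ such that:

(i) $\|A_w\|\le2D$ for every $w$;

(ii) $\|A_{w'}|_{F_w}-A_w\|\le\delta$ whenever $w'$ is a child of $w$;

(iii) $\mathbb E\|A_ov\|\ge\|v\|/2$ for every $v\in F_o$.

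*Proof.* Scale the embedding $f$ so that $\|x-y\|\le\|f(x)-f(y)\|\le D\|x-y\|$. Extend each coordinate of $f$ to a $D$-Lipschitz function on the ambient space. Then convolve with a smooth probability density supported in the ball of radius $\sigma$. This gives a smooth map $g$ that is $\Lambda$-Lipschitz, where $\Lambda=kD$, and is within $\Lambda\sigma$ of $f$ on $\mathcal N$. Consequently, for $x,y\in B_w$,
$$\|x-y\|-6\Lambda\sigma\le\|g(x)-g(y)\|\le D\|x-y\|+6\Lambda\sigma.\tag{6}$$

We use the following shift estimate. Let $\zeta$ be uniform in the ball of radius $\rho$ of a space of dimension at most $d$. Let $u$ be a vector of that space with $\|u\|\le\rho$. If $\|\phi\|\le\Lambda$ pointwise, then
$$\|\mathbb E\phi(\zeta+u)-\mathbb E\phi(\zeta)\|\le2\Lambda d\|u\|/\rho.\tag{7}$$
This holds because the ball and its translate both contain a common ball of radius $\rho-\|u\|$.

Let $\zeta_w$ be independent and uniform in $B_w$. For $x\in F_o$ and a vertex $w$ with root path $o=w_0,\dots,w_t=w$, put
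$$y_w=x+\sum_{i=0}^t\tau^{2i+2}\zeta_{w_i},\qquad A_w^x=\mathbb E_\zeta\,g'(y_w)|_{F_w}.$$
We take $A_w=A_w^x$, with $x$ uniform in $\frac12B_o$.

Fix $x\in\frac12B_o$ and a unit vector $v\in F_w$. Put $s=\tau^{2t+3}$ and
$$J=\mathbb E_\zeta\frac{g(y_w+sv)-g(y_w)}s=\int_0^1\mathbb E_\zeta\,g'(y_w+\theta sv)v\,d\theta.$$
Applying (7) to the variable $\tau^{2t+2}\zeta_w$ gives $\|J-A_w^xv\|\le2\Lambda d\tau$. Both $y_w$ and $y_w+sv$ lie in $B_w$, so (6) gives $\|J\|\le D+6\Lambda\tau$. This proves (i).

For a child $w'$, define $J'$ with the same $s$ and $v$, but with $y_{w'}$ in place of $y_w$. The same application of (7) gives $\|J'-A^x_{w'}v\|\le2\Lambda d\tau$. Since $\|y_{w'}-y_w\|\le s\tau$, we also have $\|J'-J\|\le2\Lambda\tau$. This proves (ii).

Finally, let $v\in F_o$ be a unit vector. The integral $\int_0^1A_o^{x+\theta\tau v}v\,d\theta$ is within $2\Lambda\tau$ of $(g(x+\tau v)-g(x))/\tau$. By (6), its norm is at least $1-8\Lambda\tau$. Applying (7) to the variable $x$ gives
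$$\mathbb E_x\|A_o^xv\|\ge\int_0^1\mathbb E_x\|A_o^{x+\theta\tau v}v\|\,d\theta-4\Lambda d\tau\ge1-12\Lambda d\tau\ge\tfrac12.\qquad∎$$

The next lemma turns (iii) into a lower bound on peaks. Here $I$ is a singleton.

**Lemma 8.** Let $A:V\to\ell_p^k$ be a random linear map with $\|A\|\le2D$ and $\mathbb E\|Av\|\ge\|v\|/2$ for all $v\in V$. Then every fixed labelling $X$ satisfies $\mathbb E\,\psi_A(X)^p\ge(2D)^{-C}$.

*Proof.* Put $\xi_j(x)=(A1_{X=x})_j$ and $S_s=\sum_j\|\xi_j\|_s^p$, so that $S_\infty=\psi_A(X)^p$. With independent standard Gaussians $\gamma,\gamma_x$,
$$S_p=\sum_x\|A1_{X=x}\|_p^p,\qquad S_2=\frac{\mathbb E_\gamma\big\|A\sum_x\gamma_x1_{X=x}\big\|_p^p}{\mathbb E|\gamma|^p}.$$
Both right sides equal 1 if $A$ is omitted. Hence $S_p$ and $S_2$ are at most $(2D)^p$, and each has mean at least $2^{-p}$.

Let $s=\min(p,2)$, $t=\max(p,2)$ and $\theta=s/t<1$. We have $\|\xi_j\|_t\le\|\xi_j\|_s^\theta\|\xi_j\|_\infty^{1-\theta}$, so Hölder's inequality gives $S_t\le S_s^\theta S_\infty^{1-\theta}$. By Jensen's inequality, $2^{-p}\le(2D)^{p\theta}(\mathbb ES_\infty)^{1-\theta}$. ∎

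## 5. The lower bound

**Theorem 9.** There is $K=K(p)\ge1$ with the following property. Let $h\ge1$ be an integer, let $D\ge1$, and let $q\ge(2^hD)^K$ be a prime power. Then some finite set $\mathcal N\subset\ell_p$ with $\log|\mathcal N|\le q^{Kh}$ does not embed with distortion $D$ into $\ell_p^k$ for $k=q^{2^h-1}$.

*Proof.* Put $T=2^h$, $k=q^{T-1}$ and $\delta=1/q$. Take $\Omega,V,X$ from Proposition 6.

*The set.* Let $\mathcal Q$ be the family of all fibres of all possible values of $X$, so that $|\mathcal Q|\le\Delta$. Our tree consists of the sequences $w=(Q_1,\dots,Q_t)\in\mathcal Q^t$ with $0\le t\le T$, ordered by extension. Put $Q_w=Q_1\cap\dots\cap Q_t$, with $Q_o=\Omega$. Define
$$F_w=\sum_{u\text{ a prefix of }w}1_{Q_u}\cdot V,$$
where the prefixes include $o$ and $w$. Then $F_o=V$ and $\dim F_w\le d:=(T+1)\Delta$.

Let $\mathcal N\subset L_p(\Omega)$ be the set of Section 4. The space $L_p(\Omega)$ is isometric to a subspace of $\ell_p$. Since $T,D\le q$,
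$$\log|\mathcal N|\le(T+1)\log\Delta+d\log(3\tau^{-2T-4})\le q^{Ch}.$$

Suppose that $\mathcal N$ embeds into $\ell_p^k$ with distortion $D$. Apply Lemmas 7 and 8, and average over $X$. We can then fix maps $A_w$ that satisfy (i), (ii) and
$$\big(\mathbb E_X\,\psi_{A_o}(X)^p\big)^{1/p}\ge(2D)^{-C}.\tag{8}$$

Let $X^1,\dots,X^T$ be independent copies of $X$. Let $I_t$ be the set of sequences $(Q_1,\dots,Q_t)$ in which each $Q_s$ is a fibre of $X^s$. The sets $Q_w$ with $w\in I_t$ partition $\Omega$; some may be empty. For $1\le t\le T$, define
$$\Phi_t=\Big(\mathbb E\sum_{j=1}^k\max_{w\in I_t}\big|(A_w1_{Q_w})_j\big|^p\Big)^{1/p}.$$

*$\Phi_t$ changes slowly.* Let $1\le t<T$. Given $X^1,\dots,X^{t-1}$, define
$$\mathbf A:V\to\ell_p([k]\times I_{t-1}),\qquad \mathbf Av=\big(A_u(1_{Q_u}v)\big)_{u\in I_{t-1}}.$$
The sets $Q_u$ are disjoint, so (i) gives $\|\mathbf A\|\le2D$.

Let $w\in I_t\cup I_{t+1}$ have prefix $u\in I_{t-1}$. By Proposition 6(a), $1_{Q_w}\in1_{Q_u}V\subseteq F_u$. By (ii),
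$$\|A_w1_{Q_w}-A_u1_{Q_w}\|\le2\delta\|1_{Q_w}\|.$$
The numbers $\|1_{Q_w}\|^p$ sum to 1 over $I_t$, and also over $I_{t+1}$. Therefore
$$\Big|\Phi_t-\big(\mathbb E\,\psi_{\mathbf A}(X^t)^p\big)^{1/p}\Big|\le2\delta,\qquad\Big|\Phi_{t+1}-\big(\mathbb E\,\psi_{\mathbf A}(X^t,X^{t+1})^p\big)^{1/p}\Big|\le2\delta.$$

The map $\mathbf A$ is independent of $(X^t,X^{t+1})$, so Proposition 6(c) gives $|\Phi_{t+1}-\Phi_t|\le Chq^{-c}D$. For $t=1$ we have $\mathbf A=A_o$. Together with (8), this yields
$$\Phi_T\ge(2D)^{-C}-CThq^{-c}D.\tag{9}$$

*$\Phi_T$ is small.* Suppose that the common kernel of $X^1,\dots,X^{t-1}$ is nonzero. By Proposition 6(b), adding $X^t$ makes it strictly smaller, except with probability at most $h/q$. Also $\dim\Omega\ge T$. So, with probability at least $1-Th/q$, every $Q_w$ with $w\in I_T$ has measure at most $q^{-T}$.

On this event, each of the $k$ terms in the definition of $\Phi_T^p$ is at most $(2D)^pq^{-T}$. In every case their sum is at most $\sum_{w\in I_T}\|A_w1_{Q_w}\|^p\le(2D)^p$. Hence
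$$\Phi_T^p\le(2D)^p\big(kq^{-T}+Th/q\big)\le(2D)^p\cdot\frac{2Th}q.\tag{10}$$

Inequalities (9) and (10) give $(2D)^{-C}\le C2^hhq^{-c}D$. This is false for $q\ge(2^hD)^K$ when $K$ is large enough in terms of $p$. ∎

*Proof of Theorem 1.* Put $D=(\log n)^\varepsilon$ and $h=\lfloor1/(3K^2\varepsilon)\rfloor$. If $c$ is small, then $h\ge1$. The lower bound on $\varepsilon$ gives $h\le1/\varepsilon\le\log D$, so $2\le2^h\le D$.

Choose a power of two $q$ with $D^{2K}\le q\le D^{3K}$. Theorem 9 gives a set with
$$\log|\mathcal N|\le D^{3K^2h}\le\log n.$$
Add points so that it has exactly $n$. Then
$$k_p(n,D)>q^{2^h-1}\ge(\log n)^{\varepsilon(2^h-1)}.$$
For sufficiently small $c$, we have $\varepsilon(2^h-1)\ge e^{c/\varepsilon}$ whenever $\varepsilon\le c$. This proves the first assertion. The second follows by taking $\varepsilon=(\log\log n)^{-1/2}$. ∎

## 6. Two consequences

### Information distances

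*Proof of Corollary 2.* If $f$ has order $p$, then
$$D_f(\mu,\nu)\asymp\sum_i\frac{|\mu_i-\nu_i|^p}{(\mu_i+\nu_i)^{p-1}}\asymp\big\|\mu^{1/p}-\nu^{1/p}\big\|_p^p,\tag{11}$$
with constants depending only on $f$. So the distributions on $k$ outcomes, with distance $D_f^{1/p}$, embed into $\ell_p^k$ with bounded distortion.

Conversely, given a finite subset of $\ell_p^N$, send each point $x$ to the distribution
$$\mu_x=\tfrac1{2N}(\mathbf 1+sx,\ \mathbf 1-sx)$$
on $2N$ outcomes, where $s>0$ is small. By (11), $D_f(\mu_x,\mu_y)\asymp s^pN^{-1}\|x-y\|_p^p$.

Thus $D_f$ has polylogarithmic dimension reduction exactly when $\ell_p$ does. This holds for $p=2$ by [JL], as in [AKMVV]. It fails for $p=1$ by [BC], and for every other $p$ by Theorem 1. ∎

### The uniform approximation function of $L_p$

Fix $\lambda>1$. Let $u_p(d,\lambda)$ be the least $u$ such that, for every subspace $E\subset L_p[0,1]$ of dimension at most $d$, some operator on $L_p[0,1]$ of norm at most $\lambda$ and rank at most $u$ is the identity on $E$. Bourgain [B] proved an exponential upper estimate, showed that no polynomial estimate holds, and left the precise behaviour open.

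**Theorem 10.** For every fixed $\lambda$ and all large $d$, we have $u_p(d,\lambda)\ge\exp\big(d^{\,c/\log\log d}\big)$.

*Proof.* Take $\Omega$ and $X$ from Section 3. Let $E$ be the span of the indicators of the fibres of all possible values of $X$. Then $\dim E\le q^{3r^2h}$. Since $L_p(\Omega)$ is isometric to a 1-complemented subspace of $L_p[0,1]$, it suffices to consider an operator $S$ on $L_p(\Omega)$ with $\|S\|\le\lambda$ and $S|_E=\mathrm{id}$.

For a map $Y$ on $\Omega$, put $t(Y)=\sum_y\langle S1_{Y=y},1_{Y=y}\rangle$. Then $t(X)=1$ and $t(\mathrm{id}_\Omega)=\operatorname{tr}S/|\Omega|$.

Suppose that $Y$ takes values in $\mathbb F^{a\times b}$, where $a>r$ and $b\le a$. Define $v_y$ from $Y$ as in (2). Then
$$\mathbb E_U\,t(Y|_U)-t(Y)=\sum_y\langle Sv_y,1_{Y=y}\rangle.$$
If $p>2$, this is at most $\lambda\epsilon_a$ in absolute value, by Hölder's inequality and the bound $\sum_y\|v_y\|_p^p\le\epsilon_a^p$. If $p<2$, the same bound follows by replacing $S$ with its adjoint, which does not change $t$.

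We have $\sum_{a\ge r}\epsilon_a\le C/q$. So reducing a largest dimension repeatedly, as in Proposition 3, gives $|\mathbb E\,t(GY)-t(Y)|\le C\lambda/q$ for all $a,b\ge r$. Apply this for $i=1,\dots,h$ to $Y=\mathsf L_{i-1}\otimes\mathrm{id}$, viewed as a $2r\times r2^{h-i}$ matrix, with $G=G_i$. We obtain
$$\Big|\frac{\operatorname{tr}S}{|\Omega|}-1\Big|\le\frac{C\lambda h}q.$$

Choose a power of two $q\ge2\lambda$, with $q\asymp\lambda h$, that makes the right side at most $1/2$. Since $|\operatorname{tr}S|\le\lambda\operatorname{rank}S$,
$$\operatorname{rank}S\ge\frac{q^{r^22^h}}{2\lambda}\ge\exp(2^h).$$
For large $d$, the choice $h=\lfloor c\log d/\log\log d\rfloor$ gives $\dim E\le d$, and the theorem follows. ∎

## References

[AKMVV] A. Abdullah, R. Kumar, A. McGregor, S. Vassilvitskii, S. Venkatasubramanian, *Sketching, embedding, and dimensionality reduction for information spaces*, arXiv:1503.05225.

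[B] J. Bourgain, *A remark on the behaviour of $L^p$-multipliers and the range of operators acting on $L^p$-spaces*, Israel J. Math. 79 (1992), 193–206.

[BC] B. Brinkman, M. Charikar, *On the impossibility of dimension reduction in $\ell_1$*, J. ACM 52 (2005).

[GNS] O. Giladi, A. Naor, G. Schechtman, *Bourgain's discretization theorem*, Ann. Fac. Sci. Toulouse Math. 21 (2012).

[JL] W. B. Johnson, J. Lindenstrauss, *Extensions of Lipschitz mappings into a Hilbert space*, Contemp. Math. 26 (1984).

[LS] V. Lafforgue, M. de la Salle, *Noncommutative $L^p$-spaces without the completely bounded approximation property*, Duke Math. J. 160 (2011).

[NR] A. Naor, K. Ren, *A threshold phenomenon for embeddings of Euclidean snowflakes and impossibility of dimension reduction*, arXiv:2609.01079.

[NRe] M. Naor, O. Reingold, *Number-theoretic constructions of efficient pseudo-random functions*, J. ACM 51 (2004).

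[O] OpenAI, *Subpolynomial dimension reduction in $L_p$*, preprint, September 2026, github.com/openai/math.

[RS] R. Raz, S. Safra, *A sub-constant error-probability low-degree test, and a sub-constant error-probability PCP characterization of NP*, STOC 1997.
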